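\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\del}{\partial}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\operatorname{Vol}}

\title{\textbf{Allen-Cahn solutions and generic density of minimal hypersurfaces in complete manifolds of finite volume}}
\author{Claude}
\date{Autonomous unpublished manuscript}

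\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $M^{n+1}$, $n+1\geq 3$, be a complete Riemannian manifold of finite volume. Dey proved that for small $\ve$ the Allen-Cahn equation on $M$ has a solution of index at most one whose energy stays bounded, and stays positive in a fixed domain, as $\ve\to0$. We prove that for every $p\geq2$ there is such a solution with index at most $p$ and energy at least $cp^{1/(n+1)}$. In index one, we localize the solution in any domain whose width exceeds the area of its boundary, which is the optimal condition. We also use the equation to prove that, for a Baire generic complete metric of finite volume, the minimal hypersurfaces of finite area are dense in $M$. This gives the generic case of Yau's conjecture for manifolds of finite volume in all dimensions $n+1\geq3$.
\end{abstract}

\section{Introduction}

The min-max theory of Almgren \cite{Alm}, Pitts \cite{Pit} and Schoen-Simon \cite{SS} produces a minimal hypersurface in each closed manifold $M^{n+1}$, $n+1\geq3$. It has \emph{optimal regularity}: it is smooth and embedded off a closed set of dimension at most $n-7$. Yau \cite{Yau} conjectured that closed three-manifolds contain infinitely many minimal surfaces. Marques-Neves \cite{MN} and Song \cite{Song1} proved this in all dimensions $3\leq n+1\leq7$. In the same dimensions, Irie, Marques and Neves \cite{IMN} showed that minimal hypersurfaces are dense for generic metrics. In higher dimensions, Li \cite{Li} obtained infinitely many minimal hypersurfaces for generic metrics, and Li and Wang \cite{LW} proved generic density in dimension $8$.

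Less is known when $M$ is not compact. Following work of Gromov \cite{Gro} and Montezuma \cite{Mon}, Chambers and Liokumovich \cite{CL} found a minimal hypersurface of finite area in every complete manifold of finite volume; see \cite{CDLZZ} for prescribed mean curvature. It is enough for them that some domain $U$ has width at least ten times the area $|\del U|$ of its boundary. For $n+1\leq7$, Stryker \cite{Str} replaced ten by any constant greater than one. Also for $n+1\leq7$, Song \cite{Song2} proved Yau's conjecture for finite volume manifolds that are thick at infinity and for finite volume hyperbolic three-manifolds. Among the metrics whose ends are foliated by hypersurfaces with areas tending to zero, he found a dense set for which minimal hypersurfaces are dense. He points out that his method does not give a generic set, because the bumpy metrics theorem fails for non-compact hypersurfaces.

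A second approach to min-max theory, due to Guaraco \cite{G}, uses the Allen-Cahn equation and its energy,
\[
AC_\ve(u):=-\ve^2\Delta u+W'(u)=0,\qquad E_\ve(u)=\int_M \ve\frac{|\nabla u|^2}{2}+\frac{W(u)}{\ve}.
\]
On closed manifolds, Gaspar and Guaraco \cite{GG1,GG2} constructed multiparameter min-max solutions and used them to reprove the theorem of \cite{IMN}. On a complete manifold of finite volume, Dey \cite[Theorem 1.1]{Dey} constructed, for small $\ve$, a solution $u_\ve$ with $\Ind(u_\ve)\leq1$ and
\[
0<\liminf_{\ve\to0}E_\ve(u_\ve,U)\leq\limsup_{\ve\to0}E_\ve(u_\ve)<\infty .
\]
Here $U$ is a domain whose relative width satisfies $\bW(U)>4|\del U|$, and the lower bound is a small constant obtained by compactness.

Our first result gives the optimal condition on $U$ and an explicit lower bound. The constant $2\si$ is the energy of the one-dimensional solution, and $\la_\ve(U)$ is the Allen-Cahn width of $U$. It is bounded as $\ve\to0$ and satisfies $\liminf\la_\ve(U)\geq2\si\bW(U)$; see Section \ref{s.width}.

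\begin{thm}\label{t.one}
Let $M^{n+1}$, $n+1\geq3$, be complete, and let $U\subset M$ be a domain with $\bW(U)>|\del U|$. For all sufficiently small $\ve$ there is a solution $u_\ve:M\to(-1,1)$ of $AC_\ve(u_\ve)=0$ with $\Ind(u_\ve)\leq1$ such that, as $\ve\to0$,
\begin{align*}
E_\ve(u_\ve)&\leq\la_\ve(U)+2\si|\del U|+o(1),\\
E_\ve(u_\ve,\Om)&\geq\la_\ve(U)-2\si|\del\Om|-o(1)\qquad\text{for every fixed domain }\Om\supset U.
\end{align*}
\end{thm}

The limit interface therefore has mass at least $\bW(U)-|\del U|$ in $\overline U$. If $M$ has finite volume, its total mass is at least $\bW(U)$. In particular, the existence statement of \cite{Str} for such domains holds in all dimensions, as asked in \cite[Section 2.5, Questions 1 and 3]{CL}. The condition $\bW(U)>|\del U|$ cannot be replaced by $\bW(U)>\alpha|\del U|$ with $\alpha<1$; see Remark \ref{r.sharp}.

Our second result replaces the single solution of \cite{Dey} by arbitrarily many.

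\begin{thm}\label{t.many}
Let $M^{n+1}$, $n+1\geq3$, be complete with finite volume, and let $U$ be a domain with $\bW(U)>|\del U|$ (such domains exist). There are $c,\eta>0$ with the following property. For every integer $p\geq2$ there are $\ve_p>0$ and $\La_p<\infty$ such that, for $0<\ve<\ve_p$, there is a solution $u_{\ve,p}:M\to(-1,1)$ of $AC_\ve(u_{\ve,p})=0$ with
\[
\Ind(u_{\ve,p})\leq p,\qquad c\,p^{\frac1{n+1}}\leq E_\ve(u_{\ve,p})\leq\La_p,\qquad E_\ve(u_{\ve,p},U)\geq\eta .
\]
\end{thm}

Choosing values of $p$ with disjoint energy ranges, we obtain any prescribed number of distinct solutions for small $\ve$. Their index and energy are bounded independently of $\ve$, and none of them escapes from $U$.

Our third result concerns minimal hypersurfaces. A \emph{minimal hypersurface of finite area} will mean the support of a non-zero stationary integral $n$-varifold of finite mass, provided this support has optimal regularity. We give the space of metrics the strong (Whitney) $C^\infty$ topology.

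\begin{thm}\label{t.dense}
Let $M^{n+1}$, $n+1\geq3$, be a connected manifold without boundary, compact or not. For a Baire generic complete metric of finite volume on $M$, the union of the minimal hypersurfaces of finite area is dense in $M$. In particular, there are infinitely many connected ones.
\end{thm}

To our knowledge, this is new in every dimension when $M$ is not compact, and for $n+1\geq9$ when $M$ is closed. The proof uses no bumpy metrics theorem, generic regularity or Weyl law. Finite volume enters it only through the following consequence of the coarea formula.
\begin{equation}\label{e.star}
\text{Every compact set lies in a domain whose boundary has arbitrarily small area.}
\end{equation}
Theorem \ref{t.dense} thus holds, more generally, in the space of complete metrics satisfying \eqref{e.star}.

We do not prove Yau's conjecture for \emph{every} metric of finite volume. Theorem \ref{t.many} does not imply it: the limit interfaces for different $p$ might differ only in multiplicity, and part of the energy might escape to infinity as $\ve\to0$. Nor do we claim that the hypersurfaces in Theorem \ref{t.dense} are limit interfaces.

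Theorem \ref{t.one} rests on the monotone orbits of the gradient flow that leave a solution of index one. Such orbits are classical \cite{Mat} (see also \cite{CG}), and their minimizing property is a variant of the one in \cite{AAC}. In Theorem \ref{t.many} a subsolution plays the role of the mean concave domain of \cite{Mon}. For Theorem \ref{t.dense} we perturb the metric in a ball as in \cite{IMN}, starting, as in \cite{Li}, from a metric for which the conclusion fails. The main new ingredient is the penalized energy of Section \ref{s.def}. It allows us to apply Sard's theorem at fixed $\ve$ and still obtain estimates that are uniform in $\ve$. The final counting argument follows the idea of \cite{Song2} that widths insensitive to a local perturbation must grow linearly. The graded energy levels used there are modelled on the cylindrical ends of \cite{Song1}.

\section{Notation and Preliminaries}

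\subsection{Notation}
Throughout, $M$ is connected and $n\geq2$.
\begin{itemize}
\item A \emph{domain} is a bounded, connected open set with smooth, possibly empty, boundary. We write $|\del U|=\mathcal H^n(\del U)$.
\item $U_r=\{x:d(x,M\setminus U)>r\}$. For small $r$ this is a domain, $(1+Cr)$-bi-Lipschitz to $U$.
\item $e(u)=\ve|\nabla u|^2/2+W(u)/\ve$ and $E(u,S)=\int_Se(u)$. We usually omit $\ve$, and write $e_h$, $E_h$ to specify a metric $h$.
\item $\cB(D)=W^{1,n+2}(D)\subset H^1(D)\cap C^0(\overline D)$ for a domain $D$.
\end{itemize}
The operations $\max$ and $\min$ are continuous on $H^1(D)$ and on $\cB(D)$. Sobolev functions have equal gradients almost everywhere on the set where they agree. Since $W$ will be even, this gives
\begin{equation}\label{e.select}
E(u,S)\leq\sum_iE(u_i,S)\quad\text{if }u(x)\in\{\pm u_1(x),\dots,\pm u_k(x)\}\text{ for a.e. }x\in S.
\end{equation}

\subsection{The Allen-Cahn equation and its limit interfaces}
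The potential $W\geq0$ is smooth and even, its only critical points are $0$ and $\pm1$, and $W(\pm1)=0<W''(\pm1)$. Put $\si=\int_{-1}^1\sqrt{W/2}$. The theorems depend only on $W|_{[-1,1]}$, so we may assume that $W''$ is positive on $[1,\infty)$ and constant near infinity. Then $E$ is a coercive $C^2$ functional on $H^1(D)$. We call its critical points \emph{Neumann solutions}. They are smooth and take values in $[-1,1]$.

The index of a solution on $M$ is defined using compactly supported variations. For fixed $\ve$, Neumann solutions on domains exhausting $M$ subconverge in $C^2_{\rm loc}$ to a solution on $M$. Upper bounds on the energy and the index pass to the limit. If the limit is not identically $\pm1$, it takes values in $(-1,1)$ by the strong maximum principle.

For the following theorem with varying metrics, see \cite[Section 2]{Man}.

\begin{thm}[\cite{HT,TW,W,G}]\label{t.conv}
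Let $h_i\to h$ in $C^\infty_{\rm loc}(M)$ and $\ve_i\to0$. Let $u_i:D_i\to[-1,1]$ solve $AC_{\ve_i}(u_i)=0$ with respect to $h_i$, where the open sets $D_i$ exhaust $M$. Assume that the energies and indices are uniformly bounded. Then, along a subsequence,
\[
e_{h_i}(u_i)\,d\vol_{h_i}\to2\si\|V\|
\]
as Radon measures, where $V$ is an $h$-stationary integral varifold of finite mass. Its support is empty or has optimal regularity, and $|u_i|\to1$ locally uniformly off $\spt V$.
\end{thm}

\subsection{Morse theory on the Hilbert space}
The next two facts are standard; compare \cite{LS}.

\begin{lem}\label{l.morse}
Let $G$ be a $C^2$ functional on a separable Hilbert space with $G(u)\geq C^{-1}\|u\|^2-C$. Assume that $\nabla G$ is proper on closed bounded sets, and that each Hessian is a compact perturbation of a positive definite isomorphism. Suppose no critical point of index at most $p$ has its value in $[a,b]$. If $(X,Z)$ is a compact polyhedral pair with $\dim X\leq p$, then every map $(X,Z)\to(\{G<b\},\{G<a\})$ is homotopic, relative to $Z$ and within $\{G<b\}$, to a map into $\{G<a\}$.
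\end{lem}

\begin{proof}
By compactness there is $\theta>0$ such that $G\leq b-3\theta$ on the image of $X$, $G\leq a-3\theta$ on the image of $Z$, and the hypothesis holds on $[a-3\theta,b]$. By the Sard-Smale theorem \cite{Sm}, we can add a small linear functional to $G$ and obtain a Morse function $G'$. We may assume that $|G'-G|<\theta$ wherever $G\leq b$ or $G'\leq b$. By lower semicontinuity of the index, we may also assume that the critical points of $G'$ with values in $[a-2\theta,b-\theta]$ have index greater than $p$.

Choose regular values $a'\in(a-2\theta,a-\theta)$ and $b'\in(b-2\theta,b-\theta)$ with $a'\leq b'$. Up to homotopy, $\{G'\leq b'\}$ is obtained from $\{G'\leq a'\}$ by attaching cells of dimension greater than $p$ \cite[Chapter I, Section 4]{Cha}. Hence this pair is $p$-connected, and the lemma follows.
\end{proof}

\begin{lem}\label{l.sard}
For fixed $h$, $\ve$ and $D$, the critical values of $E_h$ on $H^1(D)$ form a compact set of measure zero.
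\end{lem}

\begin{proof}
The set of Neumann solutions is compact in $C^{2,\alpha}(\overline D)$. By the Lyapunov-Schmidt reduction, it is locally contained in a finite-dimensional $C^\infty$ submanifold of this space. The restriction of $E_h$ to such a submanifold is $C^\infty$, and the solutions are among its critical points. Apply Sard's theorem.
\end{proof}

\subsection{Widths and test functions}\label{s.width}
Let $U$ be a domain. Consider the flat-continuous paths of mod $2$ chains of dimension $n+1$ from $\emptyset$ to $U$. The \emph{relative width} $\bW(U)$ is the infimum, over these paths, of the supremum of the boundary mass inside $U$. It is positive and monotone under inclusion, so \eqref{e.star} provides domains with $\bW(U)>|\del U|$.

The \emph{Allen-Cahn width} $\la_\ve(U)$ is the infimum of $\max E(\cdot,U)$ over the paths from $-1$ to $1$ in $H^1(U)$. By approximation and truncation, we may use paths in $\cB(U)$ with values in $[-1,1]$. We have
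\begin{equation}\label{e.width}
\liminf_{\ve\to0}\la_\ve(U)\geq2\si\bW(U),\qquad\la_\ve(U_r)\geq(1-Cr)\la_\ve(U).
\end{equation}
The first inequality is in \cite[Section 8]{G} and \cite[Section 5]{Dey}. The second follows by pulling paths back from $U_r$ to $U$.

Let $q_\ve$ be the usual truncation of the one-dimensional solution. It is odd, non-decreasing and Lipschitz, equals $1$ on $[2\sqrt\ve,\infty)$, and has energy $2\si+o(1)$. For a domain $K$ put
\[
\psi_K=q_\ve\big(d(\cdot,M\setminus K)-2\sqrt\ve\big),
\]
with $\psi_M=1$ if $M$ is closed. Then $\psi_K=1$ on $K_{4\sqrt\ve}$ and $\psi_K=-1$ outside $K$. By the coarea formula, $E(\psi_K)\to2\si|\del K|$.

The next lemma is a simple version of Guth's bend-and-cancel construction \cite{Guth}. It shows in particular that $\la_\ve(K)$ is bounded.

\begin{lem}\label{l.sphere}
Given a domain $K$ and $\de>0$, there is $L$ such that the following hold for small $\ve$, with all functions taking values in $[-1,1]$.
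\begin{itemize}
\item[(i)] There is a path $v_t$, $t\in[0,1]$, from $-1$ to $1$ in $\cB(K)$ with $E(v_t,K)\leq L$.
\item[(ii)] For every $p$ there is an odd continuous map $S^p\to\cB(K)$ with energy at most $L+p\de$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $r$ so small that the geodesic spheres of radius at most $3r$ centred in $\overline K$ are smooth and have area less than $\de/4\si$. Cover $\overline K$ by balls $B(x_i,r)$, $1\leq i\leq N$. Put
\[
y_{i,\rho}=q_\ve(\rho-d(\cdot,x_i)),\quad -2\sqrt\ve\leq\rho\leq2r,\qquad y_i=y_{i,2r}.
\]
For small $\ve$ each $y_{i,\rho}$ has energy at most $\de$, and $y_i=1$ on $B(x_i,r)$. Concatenate the paths $\rho\mapsto\max\{y_1,\dots,y_{i-1},y_{i,\rho}\}$ to obtain $v_t$. By \eqref{e.select}, (i) holds with $L=N\de$.

Define $\ga_0(\pm1)=\pm1$. Given $\ga_{k-1}$ on $S^{k-1}$, set
\[
\ga_k(\sqrt{1-t^2}\,x,t)=\max\{\ga_{k-1}(x),v_t\}\qquad(0\leq t\leq1),
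\]
and extend oddly to $S^k$. Each value of $\ga_p$ agrees pointwise, up to sign, with $1$, one of $y_1,\dots,y_N$, or one of $p$ further functions $y_{i,\rho}$. So (ii) follows from \eqref{e.select}.
\end{proof}

Let $F(s)=\int_0^s\sqrt{W/2}$ for $|s|\leq1$, extended by constants. For a ball $B$, let $\ell_B(u)$ be the mean of $F(u)$ over $B$. This is an odd continuous function of $u$.

\begin{lem}\label{l.ball}
For each compact set there are $c_0,r_0>0$ with the following property. If $B$ is a ball of radius $r\in[\ve,r_0]$ centred in this set and $|\ell_B(u)|\leq c_0$, then $E(u,B)\geq c_0r^n$.
\end{lem}

\begin{proof}
We have $|\nabla F(u)|\leq e(u)/2$ and $a:=\inf(|F|+W)>0$. By the Poincar\'e inequality,
\[
a\vol(B)\leq\int_B|F(u)|+\int_BW(u)\leq c_0\vol(B)+(Cr+\ve)E(u,B).
\]
Take $c_0\leq a/2$ sufficiently small.
\end{proof}

\section{Monotone orbits of the gradient flow}\label{s.flow}

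In this section $\ve$ and a domain $D$ are fixed, and $\cB=\cB(D)$. For $f\in C^\alpha(\overline D)$, consider
\[
\del_tu=-AC_\ve(u)+f\ \text{ in }D,\qquad\del_\nu u=0\ \text{ on }\del D.
\]
This defines a smooth semiflow $\Phi_t$ on $\cB$ with precompact orbits \cite{Hen}. It obeys the comparison principle and decreases $E^f(u)=E(u)-\ve^{-1}\int_Dfu$. For small $f$ it preserves the set $\{|u|\leq2\}$, on which $E^f\to E$ uniformly as $f\to0$.

By the Sard-Smale theorem, there are arbitrarily small $f$ for which all equilibria are non-degenerate. We call such $f$ \emph{regular}, and fix one. There are then finitely many equilibria, and each orbit converges to one of them. As $f\to0$, equilibria subconverge in $C^2$ to Neumann solutions, and upper bounds on the index pass to the limit.

\begin{lem}\label{l.avoid}
Let $X$ be a finite simplicial complex. Every continuous map $X\to\cB$ is a uniform limit of continuous maps $\ga$ with the following property: for each $k$ and each $x$ in the $k$-skeleton, the orbit of $\ga(x)$ converges to an equilibrium of index at most $k$.
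\end{lem}

\begin{proof}
The stable set of an equilibrium of index $j$ is a countable union of $C^1$ submanifolds $S$ of codimension $j$ \cite[Theorem 6.1.9]{Hen}. Indeed, it is the union of the preimages of the local stable manifold under the maps $\Phi_m$, and $d\Phi_m$ has dense range by backward uniqueness for the adjoint equation.

Approximate the given map by a map $\ga'$ that is affine on each simplex of a subdivision. If $\Delta$ is an open simplex of dimension less than $j$, the map $S\times\Delta\to\cB$, $(u,x)\mapsto u-\ga'(x)$, is Fredholm of negative index. Its image is therefore meagre. Take $\ga=\ga'+v$, with $v$ small and outside these countably many images.
\end{proof}

\begin{lem}\label{l.mono}
Let $z$ be an equilibrium of index one. The closure $\Gamma(z)$ of its unstable manifold is an ordered arc joining two equilibria $z^-<z<z^+$ of index zero. Every $v\in\Gamma(z)$ minimizes $E^f$ among the $H^1$ functions lying between $z$ and $v$.
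\end{lem}

\begin{proof}
The unstable manifold is tangent to the first eigenfunction, which is positive on $\overline D$. So it consists of $z$ and two orbits, with $\del_tv>0$ on one and $\del_tv<0$ on the other for very negative $t$. These signs persist by the maximum principle. We treat the increasing orbit $v(t)$, with limit $z^+$; the other case is symmetric.

Let $\phi>0$ be the first eigenfunction at $z^+$. If its eigenvalue were negative, the positive quantity $\int(z^+-v(t))\phi$ would increase for large $t$, although it tends to zero. Hence $z^+$ has index zero.

Let $w\geq z$ and put $w_t=\max\{w,v(t)\}$. For $s>0$ the function $\xi=w_t-w_{t+s}$ is non-positive, and $|\xi|\leq Cs$ for $t,t+s$ in a compact interval. Where $\xi\neq0$ we have $w_{t+s}=v(t+s)$. Since $W''$ is bounded,
\[
E^f(w_t)-E^f(w_{t+s})\geq dE^f(v(t+s))[\xi]-C\|\xi\|_{L^2}^2
=-\ve^{-1}\int_D\xi\,\del_tv(t+s)-C\|\xi\|_{L^2}^2\geq-Cs^2 .
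\]
Summing over finer and finer partitions shows that $E^f(w_t)$ is non-increasing. As $t\to-\infty$, $w_t\to w$ in $H^1$. If $w\leq v(T)$, then $w_T=v(T)$, and so $E^f(v(T))\leq E^f(w)$. If $w\leq z^+$, let $t\to\infty$ instead.
\end{proof}

\begin{lem}\label{l.chain}
Let $\ga:[0,1]\to\{E^f<c\}$ have the property in Lemma \ref{l.avoid}. Then the limits of the orbits of $\ga(0)$ and $\ga(1)$ are joined by a finite, possibly empty, chain of arcs $\Gamma(z)$ with $E^f(z)<c$.
\end{lem}

\begin{proof}
Consider the finite graph whose vertices are the equilibria of index zero and whose edges are these arcs. Assign to $x\in[0,1]$ the component containing the limit of the orbit of $\ga(x)$. The basins of the vertices are open. An orbit passing sufficiently close to an equilibrium $z$ of index one either converges to $z$ or follows $\Gamma(z)$ into the basin of $z^+$ or $z^-$. So the assignment is locally constant, and hence constant.
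\end{proof}

\section{A deformation lemma}\label{s.def}

Fix a non-empty open set $O\subset M$. Call a metric \emph{$O$-free} if none of its minimal hypersurfaces of finite area meets $O$. Let $g$ be a complete $O$-free metric, let $0\leq\beta\in C_c^\infty(O)$, and put $g_t=e^{2t\beta}g$. Throughout this section we assume:
\begin{equation}\label{e.H}
\text{every }g_t,\ 0\leq t\leq1,\text{ lies in the closure of the set of $O$-free metrics.}
\end{equation}
We will show that families of functions can then be transferred from $g_0$ to $g_1$ with almost no increase of the maximal energy.

Choose $\varphi\in C^\infty_c(O)$ with $0\leq\varphi\leq1$ and $\varphi=1$ near $\spt\beta$. For a metric $h$ write $h^\tau=e^{2\tau\varphi}h$. On a domain $D\supset\spt\varphi$, define
\[
m_h(u)=\frac{d}{d\tau}\Big|_{\tau=0}E_{h^\tau}(u)=\int_D\varphi\Big((n-1)\ve\frac{|\nabla u|^2}2+(n+1)\frac{W(u)}\ve\Big)d\vol_h .
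\]
Since $n\geq2$ and $\varphi^2\leq\varphi$,
\begin{equation}\label{e.m}
\int\varphi\,e_h(u)\leq m_h(u)\leq(n+1)\int\varphi\,e_h(u),\qquad 0\leq\del_\tau m_{h^\tau}(u)\leq(n+1)m_{h^\tau}(u).
\end{equation}
There is also $C_1=C_1(n,\beta)$ such that, for $0\leq t\leq t'\leq1$,
\begin{equation}\label{e.t}
E_{g_t}(u)\leq E_{g_{t'}}(u)\leq E_{g_t}(u)+C_1(t'-t)\int\varphi\,e_{g_t}(u).
\end{equation}
By the monotonicity formula, there is $\eta_0>0$ such that $2\si\int\varphi\,d\|V\|>\eta_0$ whenever $t\in[0,1]$ and $V$ is a $g_t$-stationary integral varifold whose support meets $\spt\beta$.

\begin{lem}\label{l.gap}
Fix $0<\eta\leq\eta_0/2$, an integer $p$ and a number $\La'$. Consider Neumann solutions $u$ on $(D,h)$ with index at most $p+1$ and energy at most $\La'$.
\begin{itemize}
\item[(i)] There are a $C^\infty_{\rm loc}$-neighbourhood $\cV$ of the arc $\{g_t\}$, a compact set $Q$ and $\ve_1>0$ such that $m_h(u)\notin[\eta,2\eta]$ whenever $h\in\cV$, $D\supset Q$ and $\ve<\ve_1$.
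\item[(ii)] If $h$ is $O$-free, there are a compact set $Q_h$ and $\ve_h>0$ such that $m_h(u)<\eta$ whenever $D\supset Q_h$ and $\ve<\ve_h$.
\end{itemize}
\end{lem}

\begin{proof}
If (i) fails, Theorem \ref{t.conv} and \eqref{e.m} give, for some $t$, a $g_t$-stationary limit varifold $V$ with $0<2\si\int\varphi\,d\|V\|\leq2\eta\leq\eta_0$. Its support meets $O$ and misses $\spt\beta$. Since $g_t=g$ outside $\spt\beta$, it is a minimal hypersurface of finite area for $g$. This is impossible, because $g$ is $O$-free. If (ii) fails, Theorem \ref{t.conv} directly gives such a hypersurface for $h$ that meets $O$.
\end{proof}

Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,\eta]$ and $\chi=1$ on $[2\eta,\infty)$. We next construct a version of $E_h+s\chi(m_h)$ whose critical points still solve the Allen-Cahn equation, for a nearby metric.

\begin{lem}\label{l.pen}
There is $s_1=s_1(n,\chi)>0$ with the following property. For all $h$, $\ve$ and $D\supset\spt\varphi$, there are functionals $G_s$ on $H^1(D)$, $0\leq s\leq s_1$, which satisfy the standing assumptions of Lemma \ref{l.morse} and the following.
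\begin{itemize}
\item[(i)] $G_0=E_h$, and $0\leq G_{s'}-G_s\leq s'-s$ for $s\leq s'$.
\item[(ii)] $G_s(u)=E_h(u)+s\chi(m_h(u))$ if $m_h(u)\notin(\eta,2\eta)$.
\item[(iii)] A critical point $u$ of $G_s$ of index $k$ is a Neumann solution for a metric $h^\tau$, where $\tau=s\chi'(m_{h^\tau}(u))$. As a solution it has index at most $k+1$, and $E_{h^\tau}(u)\leq2G_s(u)$.
\end{itemize}
\end{lem}

\begin{proof}
For each $u$ consider the equation $\tau=s\chi'(m_{h^\tau}(u))$. By \eqref{e.m}, the $\tau$-derivative of its right side has absolute value at most $2\eta(n+1)s\sup|\chi''|$. This is at most $1/2$ if $s_1$ is small. So there is a unique solution $\tau\in[0,s\sup\chi']$, and it is a $C^2$ function of $(s,u)$. With this $\tau$ and $\mu=m_{h^\tau}(u)$, define
\[
G_s(u)=E_{h^\tau}(u)-\tau\mu+s\chi(\mu).
\]
Regarded as a function of two independent variables $(\tau,\mu)$, the right side is stationary at the chosen point. Therefore
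\[
\del_sG_s(u)=\chi(\mu)\in[0,1],\qquad dG_s(u)=dE_{h^\tau}(u).
\]
The first identity gives (i), and hence coercivity. If $m_h(u)\notin(\eta,2\eta)$, then $\tau=0$ solves the equation, which gives (ii).

By the second identity, the Hessians of $G_s$ and $E_{h^\tau}$ at $u$ differ by a form of rank at most one. This gives the index bound and the required form of the Hessian. Along any sequence we may assume that $\tau$ converges, so the properness of $\nabla G_s$ on closed bounded sets follows from that of $\nabla E_{h^\tau}$. Finally, $E_{h^\tau}\leq e^{(n+1)\tau}E_h\leq2G_s$ if $s_1$ is small.
\end{proof}

\begin{lem}\label{l.def}
Assume \eqref{e.H}. Fix an integer $p$, numbers $\La,\de>0$ and a domain $K$. For all sufficiently small $\ve$ there is a domain $D\supset\overline K$ with the following property. Let $c\leq\La$, let $(X,Z)$ be a compact polyhedral pair with $\dim X\leq p$, and let $\ga:X\to H^1(D)$ be continuous with
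\[
E_{g_0}(\ga)\leq c\ \text{ on }X,\qquad E_{g_1}(\ga)\leq c-\de\ \text{ on }Z.
\]
Then $\ga$ is homotopic, relative to $Z$ and within $\{E_{g_0}<c+\de\}$, to a map into $\{E_{g_1}<c+\de\}$.
\end{lem}

\begin{proof}
We may assume that $\de\leq1$. The constants are chosen in the following order.
\begin{itemize}
\item Choose $\eta\leq\eta_0/2$ with $2C_1\eta\leq\de/8$, and fix $\chi$. Let $\cV$ be given by Lemma \ref{l.gap} with $\La'=2(\La+1)$.
\item Choose $0<s\leq\min\{s_1,\de/2\}$ and a smaller neighbourhood $\cV'$ of the arc such that $h^\tau\in\cV$ for $h\in\cV'$ and $0\leq\tau\leq s\sup\chi'$.
\item Choose an integer $N$ with $C_1(\La+1)/N\leq s$. Put $t_j=j/N$, $\vartheta=\de/(8N)$ and $\theta=\vartheta/(\La+1)$.
\item By \eqref{e.H}, choose $O$-free metrics $h_j\in\cV'$, $0\leq j<N$, such that the energy measures of any function for $h_j$ and $g_{t_j}$ agree up to a factor $1+\theta$ on all of $M$.
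\item Take $\ve$ small and $D$ large, so that Lemma \ref{l.gap} (i) holds and (ii) holds for each $h_j$.
\end{itemize}
Note that $s$ and $N$ are fixed before the metrics $h_j$ and before $\ve$.

Put $c_j=c+4j\vartheta$, so that $c_N=c+\de/2$. Starting from $\ga_0=\ga$, we construct maps $\ga_j$ that agree with $\ga$ on $Z$ and satisfy $E_{g_{t_j}}(\ga_j)\leq c_j$. Suppose $\ga_j$ is given, and let $G_r$, $0\leq r\leq s$, be the functionals of Lemma \ref{l.pen} for $h=h_j$.

Let $u$ be a critical point of $G_r$ with index at most $p$ and $G_r(u)\leq\La+1$. By Lemma \ref{l.pen} (iii) and Lemma \ref{l.gap} (i), $m_{h^\tau}(u)\notin[\eta,2\eta]$. Hence $\tau=0$, and $u$ is a Neumann solution for $h$. Lemma \ref{l.gap} (ii) now gives $m_h(u)<\eta$, so $G_r(u)=E_h(u)$ is a critical value of $E_h$. By Lemma \ref{l.sard}, there is an interval
\[
[a,a+\rho]\subset(c_j+\vartheta,c_j+2\vartheta),\qquad\rho>0,
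\]
containing no critical value of $E_h$. Thus Lemma \ref{l.morse} applies on this same interval to every $G_r$.

Initially $G_0(\ga_j)\leq(1+\theta)c_j<a$. On $Z$ we have $G_r(\ga)\leq c-\de+\vartheta+s<a$ for all $r$. Increase $r$ from $0$ to $s$ in finitely many steps of size at most $\rho$. Each step takes a map into $\{G_r<a\}$ to a map into $\{G_{r'}<a+\rho\}$, and Lemma \ref{l.morse} deforms it back into $\{G_{r'}<a\}$. We end with a map $\ga_{j+1}$ into $\{G_s<a\}$. All the homotopies fix $Z$ and lie in $\{E_h<a+\rho\}\subset\{E_{g_0}<c+\de\}$.

Let $u$ be a value of $\ga_{j+1}$. By \eqref{e.t},
\[
E_{g_{t_{j+1}}}(u)\leq(1+\theta)\Big(E_h(u)+\frac{C_1}N\int\varphi\,e_h(u)\Big).
\]
If $m_h(u)<2\eta$, the bracket is at most $a+2C_1\eta/N\leq a+\vartheta$. If $m_h(u)\geq2\eta$, then $E_h(u)<a-s$ by Lemma \ref{l.pen} (ii), and the bracket is at most $a-s+C_1(\La+1)/N\leq a$. In both cases
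\[
E_{g_{t_{j+1}}}(u)\leq(1+\theta)(c_j+3\vartheta)\leq c_{j+1}.
\]
The map $\ga_N$ is the required one.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{t.one}}
Put $U'=U_{4\sqrt\ve}$ and $\la'=\la_\ve(U')$. By \eqref{e.width} and the boundedness of $\la_\ve(U)$, we have $\la'\geq\la_\ve(U)-o(1)$. Hence $\la'>E(\psi_U)$ for small $\ve$. Fix such an $\ve$ and a domain $D\supset\overline U$.

Take a path $\zeta$ from $-1$ to $1$ in $\cB(U)$ with $|\zeta|\leq1$ and energy less than $\la_\ve(U)+\ve$. Extend $\min\{\zeta,\psi_U\}$ by $-1$ to $D$. This is a path from $-1$ to $\psi_U$ with energy less than
\[
c_\ve=\la_\ve(U)+E(\psi_U)+\ve .
\]
Take a small regular $f$, and apply Lemmas \ref{l.avoid} and \ref{l.chain}. We obtain a new path from $-1$ to $\psi_U$. It consists of two short segments, the two orbits that start at the perturbed endpoints, and arcs $\Gamma(z)$ with $E^f(z)<c_\ve$.

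If $f$ and the perturbation are small, the energy is less than $\la'$ along the segments and the two orbits, including their limits. The restriction of the whole path to $U'$ joins $-1$ to $1$. So one of the arcs $\Gamma(z)$ contains a function $v$ with $E(v,U')\geq\la'$.

Let $\Om$ be a domain with $U\subset\Om\subset D$. Put $\theta=\max\{1,\|z\|_\infty,\|v\|_\infty\}$. Since $v$ lies between equilibria, $\theta\to1$ as $f\to0$. Define
\[
w=\max\{z,\min\{v,-\theta\psi_\Om\}\}\ \text{ if }v\geq z,\qquad w=\min\{z,\max\{v,\theta\psi_\Om\}\}\ \text{ if }v\leq z.
\]
Then $w$ lies between $z$ and $v$, equals $z$ on $U'$, and equals $v$ outside $\Om$. By \eqref{e.select},
\[
E(w)\leq E(z,\Om)+E(v,D\setminus U')+E(\theta\psi_\Om,\Om).
\]
Lemma \ref{l.mono} gives $E^f(v)\leq E^f(w)$. Therefore
\[
\la'\leq E(v,U')\leq E(z,\Om)+E(\psi_\Om)+o(1)\qquad\text{as }f\to0 .
\]
The equilibrium $z$ does not depend on $\Om$. Let $f\to0$, and then let $D$ exhaust $M$. We obtain a solution $u_\ve$ on $M$ with $\Ind(u_\ve)\leq1$, $E(u_\ve)\leq c_\ve$, and
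\[
E(u_\ve,\Om)\geq\la'-E(\psi_\Om)\qquad\text{for every domain }\Om\supset U.
\]
Taking $\Om=U$ shows that $u_\ve\not\equiv\pm1$, so $|u_\ve|<1$. Since $E(\psi_\Om)\to2\si|\del\Om|$, the theorem follows. \qed

\begin{rmk}\label{r.sharp}
Consider $dr^2+\tanh^2r\,g_{S^n}$ on $\mathbb R^{n+1}$. This metric has bounded geometry, so a stationary integral varifold of finite mass has compact support. The function $\log\cosh r$ is strictly convex, so the varifold is zero. By Theorem \ref{t.conv}, there are no solutions with bounded index and energy whose energy in a fixed domain stays positive as $\ve\to0$.

The balls $U=\{r<R\}$ satisfy $|\del U|<|S^n|$. For large $R$ they contain regions that are almost isometric to $S^n\times[0,L]$, with $L$ as large as we like. A subset of this cylinder with half the volume has relative perimeter at least $|S^n|-o(1)$ as $L\to\infty$. Indeed, if the perimeter is bounded, the isoperimetric inequality on $S^n$ provides an almost empty slice and an almost full one, and we project to $S^n$. Thus $\liminf_{R\to\infty}\bW(U)/|\del U|\geq1$, and the constant in Theorem \ref{t.one} is optimal.
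\end{rmk}

\subsection{Proof of Theorem \ref{t.many}}
By \eqref{e.width}, we can choose $\Om=U_r$ with $\overline\Om\subset U$ and $\liminf\la_\ve(\Om)>2\si|\del\Om|$.

\textbf{Part 1. A barrier.}
For small $\ve$, every path from $-1$ to $\psi_\Om$ in $-1+H^1_0(\Om)$ reaches an energy of at least $\la_\ve(\Om_{4\sqrt\ve})>E(\psi_\Om)$. For small $\kappa>0$, let $s_\kappa<-1$ be the root of $W'=-\kappa$ near $-1$. Since $E$ is coercive, the mountain pass geometry persists for $E(u)+\kappa\ve^{-1}\int_\Om u$ on $s_\kappa+H^1_0(\Om)$, provided $\kappa$ is small in terms of $\ve$. We obtain $b\not\equiv s_\kappa$ with
\[
AC_\ve(b)=-\kappa\ \text{ in }\Om,\qquad b=s_\kappa\ \text{ on }\del\Om .
\]
The maximum principle gives $b\geq s_\kappa$. At a maximum point $x_0$ we have $W'(b)\leq-\kappa$ and $b>s_\kappa$, so $0<b(x_0)<1$. Extended by $s_\kappa$, the function $b$ satisfies $AC_\ve(b)\leq-\kappa$ weakly on $M$.

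For a domain $D\supset\overline\Om$, let $\cN=\{u\in\cB(D):u>b\text{ on }\overline D\}$. If $|f|\leq\kappa$, the open sets $\cN$ and $-\cN$ are forward invariant under the flow of Section \ref{s.flow}.

Fix $\theta\in(0,1)$ with $W''>0$ on $[\theta,\infty)$. A Neumann solution $u$ with $u>\theta$ on $\overline\Om$ belongs to $\cN$. Indeed, $u\geq-1>b$ outside $\Om$, and at a non-negative maximum of $b-u$ in $\Om$ we would have
\[
0\geq\ve^2\Delta(b-u)=W'(b)-W'(u)+\kappa>0.
\]
Since $\Om$ is connected, it follows that
\begin{equation}\label{e.theta}
\min_{\overline\Om}|u|\leq\theta\quad\text{for every Neumann solution }u\notin\cN\cup-\cN .
\end{equation}

\textbf{Part 2. Solutions on bounded domains.}
Choose $p-1$ disjoint balls $B_i\subset\Om$ with radius a fixed multiple of $p^{-1/(n+1)}$. By Lemma \ref{l.ball}, there is $c>0$ independent of $p$ such that, for small $\ve$,
\begin{equation}\label{e.lower}
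\ell_{B_1}(u)=\dots=\ell_{B_{p-1}}(u)=0\quad\Longrightarrow\quad E(u,\Om)\geq2a,\qquad a:=cp^{\frac1{n+1}}.
\end{equation}
Put $\de=a/(2p+1)$. By \eqref{e.star}, there is a domain $K\supset\overline\Om$ with $2\si|\del K|<\de$. Choose $r$ so small that the domains $K^k=K_{kr}$, $0\leq k\leq p$, have the same two properties. For small $\ve$, $E(\psi_{K^k})\leq\de$, and $\psi_{K^{k-1}}=1$ on $K^k$. Let $v_t$ and $L$ be given by Lemma \ref{l.sphere} for $K$, and set $\La_p=p(L+2\de)$.

We claim that on each domain $D\supset\overline K$ there is a Neumann solution outside $\cN\cup-\cN$ with index at most $p$ and energy in $[a,\La_p]$. Suppose not. By compactness, for all sufficiently small regular $f$ there is no equilibrium with these three properties either. Fix such an $f$ with $|f|\leq\kappa$ and $|E^f-E|<\de/4$ on $\{|u|\leq2\}$.

We construct odd continuous maps $\ga_k:S^k\to\cB(K^k)$, $0\leq k\leq p$, each of whose values $u$ satisfies:
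\begin{itemize}
\item[(i)] $|u|\leq1$ and $E(u,K^k)\leq k(L+2\de)$;
\item[(ii)] $E(u,K^k)\leq a+2k\de$, or $u>b$ on $\overline{K^k}$, or $-u>b$ on $\overline{K^k}$.
\end{itemize}
Start with $\ga_0(\pm1)=\pm1$. Given $\ga_{k-1}$, define $\ga$ on the unit $k$-ball by
\[
\ga((1-t)x)=\min\big\{\max\{\ga_{k-1}(x),v_t\},\ \psi_{K^{k-1}}\big\},\qquad x\in S^{k-1},
\]
extended by $-1$ to $D$. Its energy is at most $k(L+2\de)-\de$. For $x\in S^{k-1}$, either $E(\ga(x))\leq a+(2k-1)\de$ or $\ga(x)\in\cN\cup-\cN$. Here we use that $\psi_{K^{k-1}}=1$ on $\Om$ and that $b<-1$ outside $\Om$.

Perturb $\ga$ to a map $\ga'$ as in Lemma \ref{l.avoid}. Make the perturbation so small that the energy changes by less than $\de/4$ along the segments from $\ga(x)$ to $\ga'(x)$. Require also that these segments stay in $\cN\cup-\cN$ over the compact set of $x\in S^{k-1}$ with $E(\ga(x))\geq a+(2k-\frac34)\de$.

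The orbit of each $\ga'(x)$ converges to an equilibrium with index at most $p$ and energy at most $\La_p$. It therefore enters the open, forward invariant set
\[
\{E^f<a+\de/4\}\cup\cN\cup-\cN .
\]
By compactness, all these orbits lie in this set at a common time $T$. Attach to $\Phi_T\circ\ga'$ the collar formed by the segments and the orbits over $S^{k-1}$. The result is a map of the ball with boundary values $\ga|_{S^{k-1}}$.

Restrict its values to $K^k$ and truncate them to $[-1,1]$. Truncation lowers the energy and preserves the conditions $\pm u>b$. The resulting map satisfies (i) and (ii) and has boundary values $\ga_{k-1}$. Its odd extension to $S^k$ is $\ga_k$.

By the Borsuk-Ulam theorem, some value $u$ of $\ga_p$ satisfies $u(x_0)=0$ and $\ell_{B_i}(u)=0$ for $1\leq i\leq p-1$. Since $b(x_0)>0$, (ii) gives $E(u,\Om)\leq a+2p\de<2a$. This contradicts \eqref{e.lower} and proves the claim.

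\textbf{Part 3. Passing to the limit.}
Keep $\ve$ fixed and let $D$ exhaust $M$. The solutions $u_D$ of Part 2 subconverge to a solution $u_{\ve,p}$ with index at most $p$ and energy at most $\La_p$. Let $\xi$ be a $1$-Lipschitz function that vanishes on $B(x_0,R)$ and equals $1$ outside $B(x_0,R+1)$. Testing the equation with $\xi^2u_D$ gives
\[
E\big(u_D,D\setminus B(x_0,R+1)\big)\leq C(\ve)\vol\big(M\setminus B(x_0,R)\big).
\]
Since the volume is finite, the energies converge. Hence $E(u_{\ve,p})\geq a$, and $|u_{\ve,p}|<1$.

By \eqref{e.theta}, $\min_{\overline\Om}|u_{\ve,p}|\leq\theta$. By Theorem \ref{t.conv}, every limit varifold $V$ of $u_{\ve,p}$ as $\ve\to0$ has support meeting $\overline\Om$. The monotonicity formula gives $2\si\|V\|(U)\geq2\eta$, where $\eta>0$ depends only on $\Om$ and $U$. Thus $E(u_{\ve,p},U)\geq\eta$ for small $\ve$. \qed

\subsection{Proof of Theorem \ref{t.dense}}

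\begin{pro}\label{p.key}
Let $g$ be a complete $O$-free metric satisfying \eqref{e.star}, and let $0\leq\beta\in C^\infty_c(O)$ be non-zero. Then some metric $e^{2t\beta}g$, $0\leq t\leq1$, has a neighbourhood containing no $O$-free metric.
\end{pro}

\begin{proof}
Suppose not. Then \eqref{e.H} holds, and we use the notation of Section \ref{s.def}.

\textbf{Part 1. Choice of constants.}
Choose a small ball $B$ on which $\beta$ has a positive lower bound, and write $\ell=\ell_B$. By Lemma \ref{l.ball}, there is $\kappa>0$ such that, for small $\ve$ and every domain $K'\supset B$,
\begin{equation}\label{e.gain}
|\ell(u)|\leq c_0\quad\Longrightarrow\quad E_{g_0}(u,K')\leq E_{g_1}(u,K')-\kappa .
\end{equation}
Put $\de=\kappa/8$. Choose a domain $K\supset\spt\varphi$ with $2\si|\del K|<\de$. Let $L$ be given by Lemma \ref{l.sphere} for $(K,g_0)$ and $\de$, and fix an integer $p>L/(2\de)$.

Choose $r$ so small that the domains $K_{jr}$, $0\leq j\leq p(p+1)$, contain $\spt\varphi$ and satisfy $2\si|\del K_{jr}|<\de$. Take $\ve$ so small that each $\psi_{K_{jr}}$, $j<p(p+1)$, equals $1$ on the next domain and has energy at most $\de$. This energy is the same for all $g_t$. We also require that Lemma \ref{l.def} apply, with $\La=L+(4p+1)\de$.

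Identify $S^p$ with the boundary of the cross-polytope, with its coordinate spheres $S^0\subset S^1\subset\dots\subset S^p$. For a symmetric subpolyhedron $X\subset S^p$, put $X^k=X\cap S^k$ and $X^{-1}=\emptyset$. Let $Y^k$ be the part of $X^k$ in the closed upper hemisphere of $S^k$. Then $X^k=Y^k\cup-Y^k$ and $Y^k\cap-Y^k=X^{k-1}$.

An odd continuous map $\ga:X\to H^1(K')$, where $K'$ is one of the domains $K_{jr}$, is said to have \emph{level $c$} if
\begin{equation}\label{e.level}
E_{g_0}(\ga,K')\leq c+3k\de\quad\text{on }X^k
\end{equation}
for all $0\leq k\leq p$. Lemma \ref{l.sphere} gives a map of level $L+p\de$ with $X=S^p$ and $K'=K$.

\textbf{Part 2. Changing the metric.}
Let $\ga$ have level $c\leq L+p\de$. We claim that, after passing $p+1$ times to the next smaller domain, we can replace it by an odd map $\ga'$ on $X$ with
\begin{equation}\label{e.level1}
E_{g_1}(\ga',K')\leq c+(3k+2)\de\quad\text{on }X^k
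\end{equation}
for all $k$. Here $K'$ always denotes the current domain.

We argue by induction. Suppose that the current map $\ga$ satisfies \eqref{e.level1} for indices less than $k$, and \eqref{e.level} for indices at least $k$. Truncate its values to $[-1,1]$; this preserves oddness and these bounds. On $Y^k$, consider $\min\{\ga,\psi_{K'}\}$, extended by $-1$ to the domain $D$ of Lemma \ref{l.def}. Put $c'=c+(3k+1)\de$. By \eqref{e.select}, this map has $g_0$-energy at most $c'$ on $Y^k$, and $g_1$-energy at most $c'-\de$ on $X^{k-1}$.

Lemma \ref{l.def} deforms it, relative to $X^{k-1}$ and within $\{E_{g_0}<c+(3k+2)\de\}$, to a map into $\{E_{g_1}<c+(3k+2)\de\}$. Restrict all functions to the next domain, where $\psi_{K'}=1$. We obtain a homotopy of $\ga|_{Y^k}$ relative to $X^{k-1}$, which extends oddly to $X^k$.

For $l=k+1,\dots,p$ in turn, extend the homotopy to $Y^l$ using a retraction of $Y^l\times[0,1]$ onto $(Y^l\times\{0\})\cup(X^{l-1}\times[0,1])$, and then extend it oddly to $X^l$. Every new value on $X^l$ is either an old value on $X^l$ or a value of the homotopy on $X^k$. Since $3k+2<3l$, \eqref{e.level} still holds for the indices $l>k$. This completes the induction.

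\textbf{Part 3. Lowering the level.}
Take a fine symmetric triangulation of $X$, and let $X'$ be the union of the simplices that meet the zero set of $\ell\circ\ga'$. We may assume that $|\ell\circ\ga'|\leq c_0$ on $X'$. By \eqref{e.level1} and \eqref{e.gain}, the map $\ga'|_{X'}$ has level $c+2\de-\kappa=c-6\de$.

Starting from the map of level $L+p\de$ on $S^p$, carry out Parts 2 and 3 a total of $p$ times. We end with a map of level $L-5p\de$ on a polyhedron $X_*$. By \eqref{e.level}, its energy is at most $L-2p\de<0$, so $X_*$ is empty.

On the other hand, each of the $p$ odd functions $\ell\circ\ga'$ that we used extends to an odd continuous function on $S^p$. By the Borsuk-Ulam theorem, these extensions have a common zero. This point belongs to each of the successive polyhedra, and hence to $X_*$. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.dense}]
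Completeness, finite volume and \eqref{e.star} are invariant under bi-Lipschitz changes of metric. So the complete metrics of finite volume, and likewise the complete metrics satisfying \eqref{e.star}, form an open set $\mathcal M$ in the strong topology. In particular $\mathcal M$ is a Baire space \cite[Chapter 2, Theorem 4.4]{Hir}.

Fix a non-empty open set $O\subset M$. Suppose that an open set $\mathcal U\subset\mathcal M$ contains an $O$-free metric $g$. Choose a non-zero $0\leq\beta\in C_c^\infty(O)$ so small that $e^{2t\beta}g\in\mathcal U$ for $0\leq t\leq1$. By Proposition \ref{p.key}, $\mathcal U$ has a non-empty open subset containing no $O$-free metric. Hence the $O$-free metrics are nowhere dense in $\mathcal M$.

Let $O$ run through a countable basis of $M$. For a generic metric, each of these sets meets a minimal hypersurface of finite area, which proves density. By the monotonicity formula, the connected components of such a hypersurface form a locally finite family, so each of them is again a minimal hypersurface of finite area. Each is closed and nowhere dense. Therefore there are infinitely many.
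\end{proof}

\end{document}
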